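# The existence of parallelisms in projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lines of every finite projective space of odd dimension can be partitioned into spreads. We also prove the $q$-analogue of Baranyai's theorem in all sufficiently large dimensions: for fixed $q$ and $k$, the $k$-dimensional subspaces of $\mathbb F_q^n$ can be partitioned into spreads whenever $n$ is a large multiple of $k$. Finally, we determine all real and complex projective spaces that carry a topological parallelism, and we answer the question left open by Löwen and Steinke.

## 1. Introduction

Unless stated otherwise, dimensions are vector space dimensions. A *point* is a one-dimensional subspace. We identify a subspace with its set of points, so two subspaces are *disjoint* if they meet in $0$. A *$k$-spread* of a vector space is a partition of its points into $k$-dimensional subspaces. A *$k$-parallelism* is a partition of all $k$-dimensional subspaces into $k$-spreads. Thus a 2-parallelism of $K^n$ is a line parallelism of $\mathrm{PG}(n-1,K)$.

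The classical example is Clifford's parallelism of $\mathrm{PG}(3,\mathbb R)$. Its topological relatives have been studied by Betten, Riesinger, Löwen and Steinke; see [12]. We address the basic question of the subject: which projective spaces have a parallelism at all?

### Previous results

The space $\mathbb F_q^n$ has a $k$-spread if and only if $k\mid n$. For subsets of a finite set, Baranyai [3] proved that the same condition guarantees a parallelism. For subspaces with $1<k<n$ and $k\mid n$, existence was known, to our knowledge, only in the following cases.

| Parameters | Source |
|---|---|
| $k=2$, $n=4$ | Denniston [6], Beutelspacher [4] |
| $k=2$, $n$ a power of 2 | Beutelspacher [4] |
| $k=2$, $q=2$ | Zaicev–Zinoviev–Semakov [16], Baker [2] |
| $k=2$, $q\in\{3,4,8,16\}$ | Xu–Feng [15] |
| $(q,n,k)=(2,6,3)$ | Sarmiento [13] |

The case $k=2$ is a long-standing open problem, recently surveyed in [8]. For $k\ge3$, even finding one infinite family is Research Problem 90 of Etzion [7]; see also [10].

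### New results

**Theorem A.** *For every prime power $q$ and every even $n$, the space $\mathbb F_q^n$ has a 2-parallelism. That is, $\mathrm{PG}(d,q)$ has a line parallelism if and only if $d$ is odd.*

**Theorem B.** *For every prime power $q$ and every $k$ there is $n_0$ such that, for $n\ge n_0$, the space $\mathbb F_q^n$ has a $k$-parallelism if and only if $k\mid n$.*

Over $\mathbb R$ or $\mathbb C$, a parallelism is *topological* if the subspace $\Pi(p,L)$ through a point $p$ in the spread containing $L$ depends continuously on $(p,L)$. Here the answer is very different.

**Theorem C.** *Let $K\in\{\mathbb R,\mathbb C\}$ and $1<k<n$. Then $K^n$ has a topological $k$-parallelism if and only if $K=\mathbb R$, $k=2$ and $n\in\{4,8\}$.*

The examples in Theorem C are classical. In Section 7 we also construct a 5-dimensional regular parallelism of $\mathrm{PG}(3,\mathbb R)$ with a circle action. This answers the question of Betten and Riesinger left open in [12]. We do not estimate $n_0$, and small $n$ remain open for $k\geq3$.

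Theorem A is proved by an explicit construction in Section 2. The idea of reducing it to a special family of spreads of $\mathbb F_q^4$ is due to Xu and Feng [15], who found such families for four values of $q$. Theorem B occupies Sections 3–6. Its proof draws on Wilson's use of cyclotomy [14], and on the use of random algebraic structures with local corrections in design theory, as in [9].

**Conventions for Sections 2–6.** A *block* is a $k$-dimensional $\mathbb F_q$-subspace. It has $r=(q^k-1)/(q-1)$ points. A *tiling* of a set of points is a partition of it into blocks.

Put $F=\mathbb F_{q^k}$. An *$F$-structure* on an $\mathbb F_q$-space is an extension of its scalar multiplication to $F$. The one-dimensional $F$-subspaces form the *Desarguesian spread*, which tiles every $F$-subspace. Given a direct decomposition into summands whose dimensions are divisible by $k$, some $F$-structure makes all summands $F$-subspaces.

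## 2. Lines: proof of Theorem A

Here $k=2$, so $F=\mathbb F_{q^2}$ and blocks are lines.

**Lemma 2.1.** *Let $W$ be an $F$-space with $\dim_F W\ge2$ and Desarguesian spread $\mathcal D$. There are spreads $S(\ell,j)$, for $\ell\in\mathcal D$ and $1\le j\le q^2+q$, such that $S(\ell,j)\cap\mathcal D=\{\ell\}$ and every line outside $\mathcal D$ lies in $S(\ell,j)$ for exactly $q^2$ pairs $(\ell,j)$.*

*Proof.* First let $W=F^2$ and $\infty=0\times F$. The lines disjoint from $\infty$ are the graphs
$$[a,b]=\{(x,ax+bx^q):x\in F\},\qquad a,b\in F,$$
and $\mathcal D$ consists of $\infty$ and the lines $[a,0]$. For $b\ne0$ put
$$A_b=\{\infty\}\cup\{[a,b]:a\in F\}.$$
These $q^2-1$ spreads meet $\mathcal D$ only in $\infty$. Together they contain each line outside $\mathcal D$ that is disjoint from $\infty$ exactly once. Since $\mathrm{GL}_2(F)$ is transitive on $\mathcal D$, every $\ell\in\mathcal D$ has a family $\mathcal A(\ell)$ of $q^2-1$ spreads with the corresponding properties.

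For each of the $q+1$ one-dimensional $\mathbb F_q$-subspaces $T\subset F$, choose $\beta_T\in F\setminus T$. For $a\in F$, consider the spread $\{\infty\}\cup\{[a,b]:b\in F\}$. Its $q+1$ lines $\infty$ and $[a,b]$, $b\in\beta_T+T$, cover the same points as the $q+1$ disjoint lines
$$N(a,T,x)=\mathbb F_q\,(x,ax+\beta_Tx^q)+(0\times Tx^q),\qquad x\in F^*/\mathbb F_q^*.$$
Exchanging these two reguli gives a spread $H(a,T)$ that meets $\mathcal D$ only in $[a,0]$.

Assign to $\infty$ one copy of $A_b$ for each pair $(T,b)$ with $b\in\beta_T+T$. Assign to $[a,0]$ the family $\mathcal A([a,0])$ and the $q+1$ spreads $H(a,T)$. Each member of $\mathcal D$ receives $q^2+q$ spreads.

A line outside $\mathcal D$ meets exactly $q+1$ members of $\mathcal D$. We count its occurrences.

* A line $[a,b]$ with $b\neq0$ occurs $q^2-q-1$ times in the families $\mathcal A([a',0])$. For each $T$ it occurs once more: in $A_b$ if $b\in\beta_T+T$, and in $H(a,T)$ otherwise. The total is $q^2$.
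* A line $\langle(0,u),(x,y)\rangle$ with $u,x\ne0$ occurs $q^2-q$ times in those families. It lies in $H(a,T)$ exactly when $Tx^q=\mathbb F_qu$ and $ax+\beta_Tx^q-y\in\mathbb F_qu$. This determines $T$ and leaves $q$ values of $a$. The total is again $q^2$.

For general $W$, choose such spreads $S_X(\ell,j)$ in every two-dimensional $F$-subspace $X$, and put $S(\ell,j)=\bigcup_{X\supset\ell}S_X(\ell,j)$. This is a spread, because the sets $X\setminus\ell$ partition $W\setminus\ell$. Each line outside $\mathcal D$ lies in exactly one $X$, so the count is unchanged. ∎

*Proof of Theorem A.* The case $n=2$ is trivial, and $n=4$ is the theorem of [4, 6]. For $n\ge6$ write $\mathbb F_q^n=W\oplus L$ with $\dim L=2$, and apply Lemma 2.1 to $W$.

For each $\ell\in\mathcal D$ choose a parallelism $P(\ell,0),\dots,P(\ell,q^2+q)$ of the four-dimensional space $\ell\oplus L$, with $L\in P(\ell,0)$.

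For each line $m\notin\mathcal D$ of $W$, identify $m$ and $L$ with $F$. The lines projecting onto $m$ are the graphs $[a,b]$. Grouped by $b$, they form $q^2$ tilings of $(m\oplus L)\setminus L$. Assign these tilings bijectively to the $q^2$ pairs $(\ell,j)$ with $m\in S(\ell,j)$.

For $j\ge1$, the spread $P(\ell,j)$ and the tilings assigned to $(\ell,j)$ together form a spread of $W\oplus L$. So does $\bigcup_\ell P(\ell,0)$. Every line other than $L$ either lies in a unique $\ell\oplus L$ or projects onto a line outside $\mathcal D$. Hence every line occurs exactly once. ∎

## 3. Decomposing a nearly uniform multihypergraph

The plan for Theorem B is as follows. A large cyclic group divides almost all points into orbits, called cells. The orbit of a typical block tiles $r$ cells, so perfect matchings in a hypergraph on the cells give tilings. The atypical blocks are packed beforehand into comparatively few spreads. This section supplies the perfect matchings.

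Fix $r\geq2$, a finite set of *classes*, and a set of *types*, each a multiset of $r$ classes. Take $\Theta(m)$ vertices of each class, where $m\to\infty$. The *edges* are all $r$-sets of vertices whose multiset of classes is a type. We identify sets of edges with their indicator functions. The *degree* of a weighting at a vertex is the total weight of the edges containing it.

**Lemma 3.1.** *Assume that this hypergraph has a perfect matching. Let $\mu$ be an integer weighting with $\mu(A)=(1+o(1))\lambda_\sigma$ uniformly for edges $A$ of type $\sigma$, where $\lambda_\sigma=\Theta(\lambda)$ and $\lambda/m^{3r}\to\infty$. Let $J_1,\dots,J_\Delta$ be matchings of size $O(1)$, with each vertex covered by $o(\Delta)$ of them. Suppose that $\mu+\sum J_j$ has degree $\Delta$ at every vertex.*

*Then, for large $m$, we can write $\mu=\sum_{j=1}^\Delta M_j$, where $M_j$ is a perfect matching of the vertices not covered by $J_j$.*

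*Proof.* Let $\mathcal N$ be the space of real weightings that have degree zero at every vertex and total weight zero on every type. A *swap* is a weighting
$$s(R,R';x,y)=[R+x]+[R'+y]-[R+y]-[R'+x].$$
Here $R+x$ and $R'+y$ are disjoint edges, and $x,y$ have the same class. Swaps lie in $\mathcal N$, and the negative of a swap is a swap.

**(a) Every integral $f\in\mathcal N$ is a sum of $O(\|f\|_1)$ swaps.**

Write $\equiv$ for equality up to $O(1)$ swaps. For $x,y$ of the same class, put $\delta(x,y)=[R+x]-[R+y]$, where $R$ is any set making both terms edges. Two choices of $R$ give equivalent results, as one sees by comparing both with a third choice disjoint from them. Using a common $R$ gives $\delta(x,y)\equiv\delta(x,z)-\delta(y,z)$.

Fix a vertex $z$ in each class and write $\delta(x)=\delta(x,z)$. Fix an edge $A_\sigma$ of each type. Replacing vertices one at a time gives, for $A$ of type $\sigma$,
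$$[A]-[A_\sigma]\equiv\sum_{x\in A}\delta(x)-\sum_{x\in A_\sigma}\delta(x).$$
Multiply by $f(A)$ and sum over $A$. Everything except $f$ cancels.

**(b) Every $f\in\mathcal N$ is a real combination of swaps with coefficients $O(\|f\|_\infty m^{-r})$.**

Temporarily allow repeated vertices in edges and swaps. For each class, fix a type containing it. For an edge $A=\{x_1,\dots,x_r\}$, choose $y_i$ uniformly in the class of $x_i$. Choose $r-1$ vertices $R'_i$ uniformly in the classes that complete the class of $x_i$ to its fixed type. All choices are independent. With $R_i=\{y_1,\dots,y_{i-1},x_{i+1},\dots,x_r\}$, telescoping gives
$$\sum_i\mathbb E\,s(R_i,R_i';x_i,y_i)=[A]-\mathbb E[\{y_1,\dots,y_r\}]+\sum_i\mathbb E\big([R_i'+y_i]-[R_i'+x_i]\big).$$
The second term on the right depends only on the type of $A$. The $i$th summand of the last term depends only on $x_i$. Multiplying by $f(A)$ and summing therefore gives exactly $f$.

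A given expression $s(R_i,R_i';x_i,y_i)$ arises from $O(m^{i-1})$ edges $A$, each time with probability $O(m^{-i-r+1})$. So its coefficient is $O(\|f\|_\infty m^{-r})$. A given edge is a term of only $O(m^{r-1})$ expressions having a repetition among their $2r$ vertices. Deleting all expressions with a repetition leaves a combination $f'$ of swaps with $f-f'\in\mathcal N$ and $\|f-f'\|_\infty=O(\|f\|_\infty/m)$. Iterate, and sum the geometric series.

**(c) Choosing the matchings.**

The hypotheses give $\Delta=\Theta(\lambda m^{r-1})$. Let $\Delta z$ be the vector of total weights of the types in $\mu+\sum J_j$. Every coordinate of $z$ is $\Theta(m)$. Let $z^0$ count the edges of each type in some perfect matching.

The vector $\Delta(z-z^0)$ lies in the integer kernel of the fixed class–type incidence matrix. Expand it in a fixed integer basis of that kernel, and split each coefficient into $\Delta$ nearly equal integers. This gives integer vectors $z^1,\dots,z^\Delta$ with sum $\Delta z$ and $z^j=z+O(1)$. Each of them prescribes numbers of edges that use exactly the available number of vertices in every class.

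Independently for each $j$, choose $M_j$ uniformly among the completions of $J_j$ to a perfect matching with type counts $z^j$. Pair the edges of $M_j$ at random into *couples*, leaving at most one edge over. By symmetry, an edge of type $\sigma$ avoiding $J_j$ lies in $M_j$ with probability $(1+o(1))\lambda_\sigma/\Delta$. Two disjoint edges avoiding $J_j$ form a couple with probability $\Theta(m^{1-2r})$. By Chernoff's inequality, there is a choice in which

* $f=\mu-\sum M_j\in\mathcal N$ satisfies $\|f\|_\infty=o(\lambda)$, and
* every pair of disjoint edges is a couple $\Theta(\lambda m^{-r})$ times.

Apply (b) to $f$, round the $O(m^{2r})$ coefficients, and apply (a) to the remainder. This writes $f$ as a sum of swaps, each used $o(\lambda m^{-r})+O(m^{2r})=o(\lambda m^{-r})$ times. A pair of edges is the negative part of only $O(1)$ swaps. We can therefore perform all these swaps on different couples. Each $M_j$ remains a matching on the same vertices, and now $\sum M_j=\mu$. ∎

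## 4. Local constructions

An $\mathbb F_q$-subspace of an $F$-space is *free* if an $\mathbb F_q$-basis of it is linearly independent over $F$.

**Lemma 4.1.** *Any set of pairwise disjoint blocks in a space $Y$ extends to a spread of a space $Y'\supseteq Y$ of dimension $k\dim Y$. Any spread of a space extends to a spread of every larger space of dimension divisible by $k$.*

*Proof.* In $Y'=F\otimes Y$, the $F$-spans of the given blocks are pairwise disjoint. Replace the Desarguesian spread on each of these spans by a spread containing the given block. For the second assertion, make the smaller space an $F$-subspace and use the Desarguesian blocks outside it. ∎

**Lemma 4.2.** *For every positive multiple $d$ of $k$, there are $F$-spaces of arbitrarily large dimension that have a $d$-spread consisting of free subspaces.*

*Proof.* We use an irreducible semilinear map, as in the construction of cyclic semifields. Let $E=\mathbb F_{q^d}\supseteq F$, let $h>d$ be prime, and let $\gamma$ be a primitive element of $\mathbb F_{q^h}$. On the field $Z=E\otimes\mathbb F_{q^h}$ define $\theta(\alpha\otimes\beta)=\alpha^q\otimes\gamma\beta$.

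The map $\theta^d$ is multiplication by $\gamma^d$. Since $\gamma^d\notin\mathbb F_q$, we have $E[\gamma^d]=Z$. Thus $Z$ has no proper nonzero $\theta$-invariant $E$-subspace. It follows that $x,\theta x,\dots,\theta^{d-1}x$ are independent over $E$ for every $x\ne0$.

In particular, $L=1+\theta+\dots+\theta^{d-1}$ is bijective, so the subspaces $L(Ex)$ form a $d$-spread. If $(\alpha_i)$ is an $\mathbb F_q$-basis of $E$, then
$$L(\alpha_ix)=\sum_{j<d}\alpha_i^{q^j}\theta^jx.$$
The Moore matrix $(\alpha_i^{q^j})$ is invertible. Hence these vectors are independent over $E$, and so over $F$. ∎

**Lemma 4.3.** *Let $k\ge2$, and let $\mathcal B$ be a set of pairwise disjoint blocks in an $F$-space $Y$. There are an $F$-space $Z$, of dimension bounded in terms of $q,k,\dim Y$, and a tiling of $((Y\oplus Z)\setminus Y)\cup\bigcup\mathcal B$ in which every tile meets $Y$ in at most one point and has free projection to $Z$.*

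*Proof.* Apply Lemma 4.2 with $d=k^2-k$ to get a spread $\{Z_i\}$ of $Z$ with at least $|\mathcal B|$ members. The sets $(Y\oplus Z_i)\setminus Y$ partition the points outside $Y$. Assign distinct indices $i$ to the blocks $B\in\mathcal B$.

Give each $Y\oplus Z_i$ an auxiliary $F$-structure in which $Y$, $Z_i$ and the assigned block $B$, if there is one, are $F$-subspaces. Take its Desarguesian blocks outside $Y$. If $B$ is assigned, replace those in $B\oplus Z_i$ by a spread of $B\oplus Z_i$ whose members meet $B$ in at most one point. Such a spread is obtained by identifying $B\subset B\oplus Z_i$ with $1\otimes B\subset F\otimes B$. Every tile projects into some $Z_i$, so its projection is free. ∎

## 5. Cells and switchings

**Proposition 5.1.** *Let $k\ge3$, let $b>2q^k$ be prime, and let $k\mid w$. Suppose that $w=0$ or that $\mathbb F_q^w$ has a $k$-parallelism. Then $\mathbb F_q^{w+ab}$ has a $k$-parallelism for every sufficiently large multiple $a$ of $k$.*

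*Deduction of Theorem B.* The case $k=1$ is trivial, and $k=2$ is Theorem A. For $k\ge3$, take distinct primes $b,b'>2q^k$. The case $w=0$ gives parallelisms in dimension $a'b'$ for all large multiples $a'$ of $k$. For $b$ consecutive such multiples, the numbers $w=a'b'$ represent all multiples of $k$ modulo $kb$. Apply the proposition to each of these finitely many $w$. ∎

We now prove the proposition. Throughout, $a\to\infty$. Implied constants depend only on $q,k,b,w$, and all estimates are uniform. Put
$$Q=q^{ab},\qquad e=q^a-1,\qquad c=\frac{Q-1}{e},\qquad V=M\oplus W,$$
where $M=\mathbb F_Q$ and $W=\mathbb F_q^w$. Since $b>2r$, we have $e^r=o(Q^{1/2})$. The space $V$ has $\Theta(Q)$ points, and each lies in $D=\Theta(Q^{k-1})$ blocks.

Let $C\le\mathbb F_Q^*$ be the subgroup of order $c$. It acts on $M$ by multiplication and trivially on $W$.

The integer $c$ is coprime to $q^j-1$ for $1\le j\le k$. Indeed, suppose that a prime $p$ divides both. The order of $q^a$ modulo $p$ divides both $b$ and $j$, so it is 1. Then $c\equiv b\pmod p$, so $p=b>q^k$, which is impossible.

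A subgroup of $C$ stabilizing a $j$-dimensional subspace of $M$ has order dividing $q^j-1$. By projecting to $M$, we see that $C$ acts freely on the points outside $W$ and on the blocks not contained in $W$. Also, $H=\mathbb F_q^*\times C$ acts freely on the nonzero vectors of $M$, and hence on the vectors outside $W$.

We use the following terms.

* A *cell* is a $C$-orbit of points outside $W$. There are $\Theta(e)$ cells.
* A subspace is *separated* if its points outside $W$ lie in distinct cells.
* A block disjoint from $W$ is *good* if it is separated, and *bad* otherwise.
* A block that meets $W$ but is not contained in it is *exceptional*.
* The *pattern* of a good block is its set of $r$ cells. The $C$-orbit of the block tiles the union of these cells.
* The *degree* of a family of blocks is the largest number of its members through a point outside $W$. A family of degree at most $\varepsilon D$ has $O(\varepsilon Q^k+1)$ members.

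From now on, "orbit" means a $C$-orbit of blocks.

**Lemma 5.2.** *Let $x_1,\dots,x_j$ be independent uniform vectors in $V$. Let $u,u'$ be $\mathbb F_q$-combinations of them with linearly independent coefficient vectors, plus fixed vectors of $W$. Then $\Pr(u'\in Hu)=O(1/e)$, even if $x_1\notin W$ is fixed. Consequently, the blocks that are not good form a family of degree $O(D/e)$.*

*Proof.* For each $h\in H$, the equation $u'=hu$ implies a nontrivial homogeneous $\mathbb F_Q$-linear equation in the $M$-components of the $x_i$. This holds with probability at most $1/Q$, and $|H|=O(Q/e)$. For the last assertion take $j=k$, and note that a random block through a point outside $W$ meets $W$ with probability $O(1/Q)$. ∎

The *class* of the cell containing $\langle(x,y)\rangle$ is the subspace $\mathbb F_qy\le W$. Class $0$ has $e/(q-1)$ cells, and every other class has $e$ cells. Choose vectors $u_1,\dots,u_r$ representing the points of $\mathbb F_q^k$. The *types* are the multisets $\{\mathbb F_q\psi(u_i)\}_i$ for linear maps $\psi:\mathbb F_q^k\to W$.

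This defines a hypergraph on the cells as in Section 3, with $m=e$. It has a perfect matching. For class $0$, use the type of $\psi=0$, noting that $r\mid e/(q-1)$. For the other classes, use $e$ edges for each block of a spread of $W$.

**Lemma 5.3.** *Every pattern is an edge. An edge $A$ of type $\sigma$ is the pattern of $\mu_0(A)=(1+o(1))\gamma_\sigma\lambda$ orbits, where $\gamma_\sigma>0$ is constant and $\lambda=Q^k/(e^rc)$.*

*Proof.* The first assertion is clear. For the second, count linear maps $(\varphi,\psi):\mathbb F_q^k\to M\oplus W$ whose image has pattern $A$. Fix $\psi$ and a compatible assignment of the cells of $A$ to the $u_i$. Then $\varphi(u_i)$ must lie in a prescribed coset of $C$ if $\psi(u_i)\ne0$, and in one of $q-1$ prescribed cosets otherwise. Any such $\varphi$ is injective.

The $\varphi(u_i)$ are pairwise nonproportional linear forms in $\varphi\in\mathbb F_Q^k$. We claim that they lie in prescribed cosets for
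$$Q^k/e^r+O(Q^{k-1/2})=(1+o(1))Q^k/e^r$$
choices of $\varphi$. Expand the coset indicators in powers of a multiplicative character $\chi$ of order $e$. The trivial term gives $Q^k/e^r+O(Q^{k-1})$.

To bound the other terms, partition $\mathbb F_Q^k$ into parallel affine lines on which none of the forms is constant. On all but $O(Q^{k-2})$ of these lines the forms have distinct zeros. Weil's bound [11, Theorem 5.41] gives $|\sum_x\chi(f(x))|\le(r-1)\sqrt Q$ when $f$ has at most $r$ distinct roots and is not a constant times an $e$th power. So every nontrivial character sum is $O(Q^{k-1/2})$, which proves the claim.

Sum over $\psi$ and the assignments, and divide by $c\,|\mathrm{GL}_k(q)|$. ∎

The next lemma lets us remove unwanted blocks from a spread.

**Lemma 5.4 (switching).** *For every $\ell$ there is $\varepsilon>0$ such that the following holds for large $a$. Suppose we are given:*

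* *an $F$-structure on $V$ whose Desarguesian spread has at most $\varepsilon Q$ members that are not good;*
* *an $F$-subspace $Y$ of dimension at most $\ell$, and a set $\mathcal B$ of pairwise disjoint blocks in $Y$, all disjoint from $W$;*
* *a family $\mathcal F$ of degree at most $\varepsilon D$, and a set $\mathcal O$ of at most $\varepsilon Q$ points.*

*Then there are an $F$-subspace $X\supseteq Y$ of dimension $O_\ell(1)$ and a tiling of $(X\setminus Y)\cup\bigcup\mathcal B$ such that:*

1. *$X\setminus Y$ avoids $\mathcal O\cup W$, and each of its points is the only point of $X$ in its cell;*
2. *the tiles lie outside $\mathcal F$ and in distinct orbits.*

*Proof.* Take the tiling of Lemma 4.3. Map $Y\oplus Z$ to $V$ by a uniformly random $F$-linear map that is the identity on $Y$, and let $X$ be the image. The map is injective with probability $1-O(1/Q)$. There are boundedly many further requirements. We show that each fails with probability $O(\varepsilon)+o(1)$.

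The projection of a tile to $Z$ is free. So a tile disjoint from $Y$ is mapped to the span of $k$ independent uniform vectors. A tile meeting $Y$ is mapped to the span of a fixed point outside $W$ and $k-1$ such vectors. In both cases the image lies in $\mathcal F$ with probability $O(\varepsilon)+o(1)$.

Each vector outside $Y$ has a uniform image. This deals with $\mathcal O$, with $W$, and with the cells meeting $Y$.

Now consider two distinct points outside $Y$. If their projections to $Z$ are $F$-independent, their images are independent and share a cell with probability $O(1/e)$. Otherwise their images are spanned by $x$ and $\alpha x+y$. Here $x$ is uniform, $\alpha\in F^*$, $y\in Y$, and either $\alpha\notin\mathbb F_q$ or $y\neq0$. We count the solutions of $(h-\alpha)x=y$ over all $h\in H$.

If $\alpha\in\mathbb F_q$, then $h=\alpha$ gives no solution, and $\ker(h-\alpha)\subseteq W$ for all other $h$. This gives $O(c)$ solutions. If $\alpha\notin\mathbb F_q$, the number of solutions is at most
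$$\sum_{h\in H}|\ker(h-\alpha)|\le |H|q^w+|\{x\notin W:\alpha x\in Hx\}|=O(c+\varepsilon Q),$$
since the block $Fx$ is not good for any $x$ in the last set.

For small $\varepsilon$, all requirements can thus be met together. Every tile contains a point of $X\setminus Y$, so (1) implies that the tiles lie in distinct orbits. ∎

Given a family $\mathcal F$, call a member of a spread *defective* if it lies in $\mathcal F$ or shares its orbit with another member.

**Lemma 5.5.** *Let $\mathcal F$ have degree $o(D)$. Take an $F$-structure on $V$ and an $F$-subspace $Y^*$ with $q^{\dim Y^*}=o(e)$. Transport the structure by a uniformly random element of $\mathrm{GL}(V)$ fixing every vector of $Y^*$. With probability $1-o(1)$, the resulting Desarguesian spread has $o(Q)$ defective members.*

*Proof.* Each member outside $Y^*$ is uniform among the blocks disjoint from $Y^*$, and these are almost all blocks. So the expected number of members in $\mathcal F$ is $o(Q)$.

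Suppose that $B$ and $gB$ are both members, with $1\neq g\in C$ and $B\not\subseteq Y^*$. Since $B+Y^*$ is an $F$-subspace, $gB$ is either disjoint from it or contained in it. The expected number of pairs of the first kind is $O(Q^2c/Q^k)=o(Q)$.

In the second case, a basis $x_1,\dots,x_k$ of $B$ satisfies $gx_1=\sum\alpha_ix_i+y$ with $\alpha_i\in\mathbb F_q$ and $y\in Y^*$. Since $g\notin\mathbb F_q$, this is a nontrivial equation in the $M$-components. A random block satisfies some such equation with probability $O(c\,q^{\dim Y^*}/Q)=o(1)$. Markov's inequality finishes the proof. ∎

## 6. Proof of Proposition 5.1

Put
$$s=\lfloor\sqrt{\log e}\rfloor,\qquad t=\lceil D/(cs)\rceil.$$
We select blocks in stages. When a block is selected, its whole orbit becomes *used*. A pattern is *full* once a proportion at least $s^{-1/2}$ of its orbits is used. A block is *forbidden* if it is not good, or is used, or has a full pattern. We shall maintain the property

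$$\text{the used blocks have degree }O(D/s).\tag{$*$}$$

The number of blocks of pattern $A$ through a point in a cell of $A$ is $\mu_0(A)$. So $(*)$ implies that the blocks with full patterns have degree $O(D/\sqrt s)$. By Lemma 5.2, the forbidden blocks then have degree $o(D)$.

### Step 1. Grouping the exceptional blocks

If $w=0$, take no kernels and $t$ empty covers, and go to Step 2.

Let $w>0$, and let $D_W$ be the number of blocks of $W$ through one of its points. All blocks in an exceptional orbit have the same intersection with $W$, which we call the *trace* of the orbit. Each point of $W$ lies in the traces of exactly
$$N=(D-D_W)/c$$
exceptional orbits. Only $O(Q^{k-2}/c)=o(t)$ exceptional orbits have a trace larger than a point.

In the abstract space $W\oplus\bigoplus_p\mathbb F_q^{k-1}$, where $p$ runs through the points of $W$, take the disjoint blocks $p\oplus\mathbb F_q^{k-1}$. By Lemma 4.1 they extend to a spread $T_0$ of a space $Y_0$ of bounded dimension. A *kernel* is the image $(Y,T)$ of $(Y_0,T_0)$ under a linear embedding into $V$ that is the identity on $W$, provided that $Y$ is separated. The blocks of $T$ then lie in distinct orbits.

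We select $N-t$ kernels one at a time, together with the blocks of their spreads. We require that each kernel uses only previously unused orbits, and that each cell meets at most $t$ kernels.

To see that this is possible, take a uniformly random linear map $Y_0\to V$ fixing $W$. For each point $p$ of $W$, at least $t/2$ orbits with trace $p$ are unused. The images of the blocks $p\oplus\mathbb F_q^{k-1}$ are independent. Hence they are all unused blocks with the right traces with probability at least $s^{-O(1)}$.

The other possible failures have total probability $O(s/e)$, which is much smaller:

* The map is noninjective with probability $O(1/Q)$.
* Only $O(D)$ blocks are used, so a block of $T_0$ disjoint from $W$ has a used image with probability $O(1/Q)$.
* Only $O(N/t)=O(s)$ cells already meet $t$ kernels. The image meets one of them with probability $O(s/e)$.
* The image fails to be separated with probability $O(1/e)$. For vectors independent modulo $W$, this is Lemma 5.2. The remaining case cannot occur for an injective map, since distinct vectors with the same nonzero $M$-component lie in different $H$-orbits.

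After this selection, each point of $W$ lies in the traces of exactly $t$ unused exceptional orbits. Partition these orbits into $t$ *covers*, so that the traces in each cover partition $W$. To do so, put the $o(t)$ orbits with larger traces into different covers, and fill up with orbits whose traces are points.

In each cover choose pairwise disjoint representatives. This is possible because, for blocks $U,U'$ with disjoint traces, $gU$ meets $U'$ for at most $r^2$ elements $g\in C$.

### Step 2. Packing the covers and the bad orbits

Each cell meets $O(D/e)$ bad orbits. Greedily divide the bad orbits into $O(D/(c\sqrt e))$ *batches*, so that each cell meets at most $c/\sqrt e$ orbits of any batch. A batch has $O(Q/\sqrt e)$ members.

For each cover we construct a spread $R$ of $V$ whose blocks lie in distinct, previously unused orbits. It will consist of the representatives of the cover, representatives of at least half of the remaining orbits of one batch, and blocks that are not forbidden. Exhausting all batches requires $O(D\log Q/(c\sqrt e))=o(t)$ such spreads, so there are enough covers. Afterwards we use an empty batch.

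By Lemma 4.1, the representatives of the cover extend to a spread of a subspace $Y'\le V$ of bounded dimension. If $w=0$, take $Y'=0$. Independently choose a uniformly random $F$-structure on $V$, with Desarguesian spread $\mathcal D$, and a random representative $U$ of each remaining orbit of the batch.

A given $U$ meets $Y'$ or another representative with probability $O(e^{-1/2})$. A fixed subspace of bounded dimension is free with probability $1-O(1/Q)$. Hence the $F$-spans of two fixed disjoint subspaces of bounded dimension meet with probability $O(1/Q)$. It follows that $FU$ meets $FY'$ or another span $FU'$ with probability $O(e^{-1/2})$. Discard $U$ if this happens.

By Markov's inequality and Lemma 5.5 with $Y^*=0$, we may assume that at least half of the representatives are kept, and that $\mathcal D$ has $o(Q)$ defective members with respect to the forbidden blocks.

Call the following pairwise disjoint $F$-subspaces *sites*: the space $FY'$, the kept spaces $FU$, and the defective members of $\mathcal D$ outside these. There are $o(Q)$ sites, all of bounded dimension. By Lemma 4.1, each site $Y$ has a spread containing the representatives placed in it. Let $\mathcal B$ consist of the other members of that spread. These are disjoint from $W$.

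Apply Lemma 5.4 to the sites in turn. Let $\mathcal O$ be the union of all sites and all earlier spaces $X$. Let $\mathcal F$ consist of the forbidden blocks, the orbits of the members of $\mathcal D$, and the orbits of the earlier tiles. The last two families each have degree at most $c=o(D)$, so the lemma applies.

The representatives, the new tiles, and the members of $\mathcal D$ outside all the spaces $X$ form the required spread $R$. Select its blocks.

### Step 3. Packing the kernels

Divide the kernels into $u\le t$ groups of size at most $s$. Consider one group $(Y_1,T_1),\dots,(Y_h,T_h)$.

Translate these kernels by elements of $C$ so that their projections to $M$ are independent. At each step only $q^{O(s)}<c$ elements are excluded, and translation changes neither cells nor orbits. Put $Y^*=\sum Y_i$, so that $q^{\dim Y^*}=o(e)$. Choose an $F$-structure in which $W$ and all $Y_i$ are $F$-subspaces. By Lemma 5.5, we may assume that its Desarguesian spread $\mathcal D$ has $o(Q)$ defective members.

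Remove the defective members outside $\bigcup Y_i$ by switching, exactly as in Step 2, with $Y^*$ included in $\mathcal O$. Replace the members inside $\bigcup Y_i$ by $\bigcup T_i$. The resulting family $R$ covers each point outside $W$ once and each point of $W$ exactly $h$ times. Its blocks lie in distinct orbits, and those outside $\bigcup T_i$ are not forbidden. Select them.

We now have $t+u$ families $R$. Their $c(t+u)$ translates $gR$ have no block in common, and together they contain every bad and every exceptional block.

### Step 4. Preparing to move the surplus covers of $W$

Consider each triple $(R,g,i)$, where $R$ comes from Step 3, $g\in C$ and $2\le i\le h$. There are $c(N-t-u)\le D$ triples if $w>0$, and none otherwise.

For each triple in turn, apply Lemma 5.4 in the $F$-structure belonging to $R$. Take $Y=Y_i$, let $\mathcal B$ be the Desarguesian tiling of $Y_i\setminus W$, and let $\mathcal F$ be the currently forbidden blocks. Let $\mathcal O$ be the union of:

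* $Y^*$ and the spaces $X$ used in constructing $R$;
* the spaces $X$ already chosen in this step for the same $R$ and $g$;
* the cells meeting at least $D/s$ of the sets $X\setminus Y$ already chosen in this step.

There are $O(s)$ cells of the last kind, so $|\mathcal O|=o(Q)$.

We obtain a separated space $X\supseteq Y_i$ and a tiling $S(R,g,i)$ of $X\setminus W$ by good blocks in distinct unused orbits. Select these blocks. The set $X\setminus Y_i$ is tiled by members of $R\cap\mathcal D$. Together with $T_i$, they form a spread $T(R,g,i)\subseteq R$ of $X$. For fixed $R$ and $g$, the families $T(R,g,i)$ are pairwise disjoint.

**Verification of $(*)$.** Step 1 contributes at most $t$ to the degree of the used blocks. Steps 2 and 3 contribute at most $2tc$. In Step 4, the orbits of $S(R,g,i)$ cover once each point in a cell meeting $X$. A given cell meets $Y_i$ for at most $tc$ triples, and meets $X\setminus Y_i$ for at most $D/s+1$ triples. Thus $(*)$ holds throughout.

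### Step 5. Completing the parallelism

Let $\mu(A)$ be the number of unused orbits with pattern $A$. Step 1 used at most $t$ orbits of each pattern. Each later family $R$ or $S(R,g,i)$ used at most $c$, and used no new ones if the pattern was already full. Since $k\ge3$ and $e^r=o(Q^{1/2})$, we have $t+c=o(\lambda)$ and $\lambda/e^{3r}\to\infty$. Hence $\mu(A)=(1+o(1))\mu_0(A)$.

Put $\Delta=D-c(t+u)\sim D$. If $w>0$, the number of triples is exactly $\Delta-D_W$. For each triple, the patterns of $S(R,g,i)$ form a matching, because $X$ is separated. Add empty matchings to obtain a list $J_1,\dots,J_\Delta$. By $(*)$, each cell is covered by $o(\Delta)$ of them.

Each point outside $W$ lies in exactly $\Delta$ blocks outside the families $gR$, and all these blocks are good. Thus $\mu+\sum J_j$ has degree $\Delta$ at every cell, and Lemma 3.1 applies.

Assign the unused orbits bijectively to the occurrences of their patterns in the resulting matchings $M_j$. Add the orbits that gave $J_j$. This produces $\Delta$ tilings $P_j$ of $V\setminus W$. The families $P_j$ and $gR$ together partition the blocks not contained in $W$. If $w=0$, they are all spreads and we are done.

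Let $w>0$. To each of the $D_W$ tilings that do not belong to a triple, add one spread from a parallelism of $W$, using each spread once.

If $P_j$ belongs to $(R,g,i)$, then it contains $gS(R,g,i)$, which tiles $gX\setminus W$. The family $gR$ contains $gT(R,g,i)$, which tiles $gX$. Exchange these two subfamilies. This turns $P_j$ into a spread of $V$ and removes one surplus cover of $W$ from $gR$. After all exchanges, every $gR$ is a spread as well.

Every block occurs in exactly one of these spreads. This proves Proposition 5.1 and Theorem B. ∎

## 7. Real and complex spaces

*Proof of Theorem C.* For existence, let $\mathbb A$ be the quaternions or the octonions. Each pair $\pm u$ of imaginary units gives the spread $\{\langle x,ux\rangle:x\neq0\}$. For $x\ne0$, the map $u\mapsto ux$ is an isomorphism from $\operatorname{Im}\mathbb A$ onto $x^\perp$. So each 2-dimensional subspace lies in exactly one of these spreads, which depends on it continuously.

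Conversely, let a topological $k$-parallelism be given. Write $G=G_k(K^n)$ for the Grassmannian. For a fixed point $p$, the map $L\mapsto\Pi(p,L)$ retracts $G$ onto the set $G_p\cong G_{k-1}(K^{n-1})$ of subspaces through $p$.

Suppose that some group $H^d(G;\mathbb Q)$ is spanned by a class $\omega$ which restricts nontrivially to $G_p$ and has a nonzero power in degree $\dim G$. Then $\omega$ is the pullback of its restriction under the retraction. This is impossible, since $\dim G_p<\dim G$. For $K=\mathbb C$, the first Chern class is such an $\omega$. Hence $K=\mathbb R$.

A spread $B$ of the parallelism is compact. The sphere bundle of the tautological bundle over $B$ has total space $S^{n-1}$, and its projective bundle has total space $\mathbb RP^{n-1}$. The Leray–Hirsch theorem modulo 2 gives $k\mid n$. The base $B$ is simply connected, so the bundle is orientable. Since $H^{k-1}(S^{n-1};\mathbb Q)=0$, the Gysin sequence shows that its rational Euler class is nonzero. Thus $k=2j$ and $n=2m$ are even.

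The rational cohomology rings of $G_{2j}(\mathbb R^{2m})$ and $G_{2j-1}(\mathbb R^{2m-1})$ are those of $G_j(\mathbb C^m)$ and $G_{j-1}(\mathbb C^{m-1})$ with degrees doubled, and Pontryagin classes correspond to Chern classes; see [5]. If $j\ge2$, the first Pontryagin class is therefore an $\omega$ as above. Hence $k=2$.

Now $(x,L)\mapsto(x,\Pi(\mathbb Rx,L)\cap x^\perp)$ is a fibre-preserving homeomorphism from $S^{n-1}\times G_p$ onto the projectivized tangent bundle of $S^{n-1}$. Passing to universal covers gives homeomorphisms $\varphi_x:S^{n-2}\to S^{n-1}\cap x^\perp$ that depend continuously on $x$. Define
$$x*(\cos\vartheta,\ u\sin\vartheta)=x\cos\vartheta+\varphi_x(u)\sin\vartheta,\qquad 0\le\vartheta\le\pi.$$
Then $x*e_1=x$, and $y\mapsto e_1*y$ is a homeomorphism fixing $e_1$. So $S^{n-1}$ is an H-space. By Adams' theorem [1], only $S^0,S^1,S^3,S^7$ are H-spaces. Hence $n\in\{4,8\}$. ∎

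We finish with the question from [12, Section 2]. Equip $\mathbb R^3\times\mathbb R^3$ with the form $|x|^2-|y|^2$. Let $\mathcal H$ be a compact set of definite 2-dimensional subspaces such that each nonzero isotropic vector is orthogonal to exactly one member. As recalled in [12], $\mathcal H$ defines a topological regular parallelism of $\mathrm{PG}(3,\mathbb R)$. Its *dimension* is the projective dimension of the span of $\mathcal H$. Connected groups of isometries preserving $\mathcal H$ act on it by automorphisms.

**Proposition 7.1.** *There is a 5-dimensional topological regular parallelism of $\mathrm{PG}(3,\mathbb R)$ whose automorphism group contains a circle.*

*Proof.* Let $f(\tau)=\varepsilon(\tau^2,\tau^4,\tau^6)$, with $\varepsilon>0$ small. For $p\in S^2$ put
$$L_p=\{(v_3f(p_3),\,v):v\perp p\}=L_{-p}.$$
These subspaces are negative definite. They form a compact set, invariant under rotations of the second factor about $e_3$.

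A vector $(x,y)$ is orthogonal to $L_p$ exactly when $z(p)=y-\langle x,f(p_3)\rangle e_3$ lies in $\mathbb Rp$. If $|x|=|y|=1$, then $p\mapsto z(p)/|z(p)|$ is a contraction of $S^2$. Since $z(-p)=z(p)$, its unique fixed point gives the unique $L_p$ orthogonal to $(x,y)$. So we have a parallelism.

Suppose that $(x,y)$ is orthogonal to every $L_p$. Varying $p$ along a circle of latitude gives $y=\langle x,f(\tau)\rangle e_3$ for all $|\tau|<1$. Taking $\tau=0$ gives $y=0$, and then $x=0$. Thus the $L_p$ span $\mathbb R^6$. ∎

## References

1. J. F. Adams, On the non-existence of elements of Hopf invariant one, *Ann. of Math.* 72 (1960).
2. R. D. Baker, Partitioning the planes of $AG_{2m}(2)$ into 2-designs, *Discrete Math.* 15 (1976).
3. Zs. Baranyai, On the factorization of the complete uniform hypergraph, in *Infinite and Finite Sets*, North-Holland, 1975.
4. A. Beutelspacher, On parallelisms in finite projective spaces, *Geom. Dedicata* 3 (1974), 35–40.
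5. A. Borel, Sur la cohomologie des espaces fibrés principaux et des espaces homogènes de groupes de Lie compacts, *Ann. of Math.* 57 (1953).
6. R. H. F. Denniston, Some packings of projective spaces, *Atti Accad. Naz. Lincei Rend.* 52 (1972), 36–40.
7. T. Etzion, Problems on $q$-analogs in coding theory, arXiv:1305.6126.
8. P. Heering and V. Taranchuk, Line-parallelisms of $\mathrm{PG}(n,2)$ from Preparata-like codes, arXiv:2508.19901.
9. P. Keevash, A. Sah and M. Sawhney, The existence of subspace designs, arXiv:2212.00870.
10. M. Kiermaier, R. Laue and A. Wassermann, A new series of large sets of subspace designs over the binary field, arXiv:1603.06976.
11. R. Lidl and H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.
12. R. Löwen and G. F. Steinke, Regular parallelisms on $\mathrm{PG}(3,\mathbb R)$ admitting a 2-torus action, arXiv:2101.06095.
13. J. F. Sarmiento, On point-cyclic resolutions of the 2-(63,7,15) design associated with $\mathrm{PG}(5,2)$, *Graphs Combin.* 18 (2002).
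14. R. M. Wilson, Cyclotomy and difference families in elementary abelian groups, *J. Number Theory* 4 (1972).
15. L. Xu and T. Feng, The chromatic index of finite projective spaces, arXiv:2206.00900.
16. G. V. Zaicev, V. A. Zinoviev and N. V. Semakov, Interrelation of Preparata and Hamming codes and extension of Hamming codes to new double-error-correcting codes, *Proc. 2nd Int. Symp. Information Theory*, 1973.
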